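\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\an}{\mathfrak{a}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Holomorphic VOAs which are not lattice orbifolds]{On holomorphic vertex operator algebras which are not orbifolds of lattice vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we show that a strongly rational holomorphic vertex operator algebra need not be an orbifold of a lattice vertex operator algebra, even if all finite automorphism groups are allowed.
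We give infinitely many examples, the smallest of which has central charge $576$.
More generally, they are not orbifolds of any strongly rational vertex operator algebra with non-zero weight $1$ subspace.
\end{abstract}

\maketitle

\section*{Introduction}

Every even unimodular lattice $L$ gives a holomorphic vertex operator algebra (VOA) $V_L$, and further examples are obtained by orbifold constructions.
We say that a holomorphic VOA $V$ is an \emph{orbifold} of a VOA $X$ if, for some finite group $G$ of automorphisms of $X$, there is an embedding of the fixed-point subVOA $X^G$ into $V$ preserving the conformal vectors.
For instance, the moonshine VOA $V^\natural$ contains $V_\Lambda^+$, and hence it is an orbifold of the Leech lattice VOA $V_\Lambda$ (\cite{FLM}).
The construction was established for cyclic groups in \cite{EMS}, and non-abelian groups were treated in \cite{EG,GK}.

In small central charge, lattice orbifolds account for all known examples.
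A strongly rational holomorphic VOA of central charge $8$ or $16$ is a lattice VOA (\cite{DM}).
In central charge $24$, each of the $70$ such VOAs with non-zero weight $1$ subspace is a cyclic orbifold of $V_\Lambda$ (\cite{MS}), as is $V^\natural$.
This leads to the following question: \emph{is every strongly rational holomorphic VOA an orbifold of a lattice VOA?}
To our knowledge, no counterexample has been established.
The difficulty is that one must exclude all lattices $L$ of the given rank and all finite subgroups of $\Aut(V_L)$, and neither can be listed.
The known methods for comparing fixed-point subVOAs of lattice VOAs (\cite{Sh,LS}) concern groups of prime order.

\medskip

In this article, we answer the question in the negative (see Table \ref{Table1}).
Let $p\equiv-1\pmod{24}$ be a prime and set $m=p+1$.
Let $V[m]$ be the orbifold of $(V^\natural)^{\otimes m}$ by $\M\times PSL_2(p)$, where the Monster $\M$ acts diagonally and $PSL_2(p)$ permutes the factors.
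We prove that, for $p=23$ and for all but finitely many other $p$, the VOA $V[m]$ is not an orbifold of any simple self-dual VOA $X$ of CFT type with $X_1\neq0$ (Theorem \ref{TMain}).
In particular, it is not an orbifold of a lattice VOA (Corollary \ref{CMain}).
Note that $V[m]$ is reached from a lattice VOA in two steps.
We do not settle the weaker question in which orbifold constructions may be iterated.

\begin{table}[ht]
\caption{Is $V$ an orbifold of a lattice VOA?}\label{Table1}
\begin{tabular}{|c|c|c|c|}
\hline
Central charge & Holomorphic VOA $V$ & Answer & Reference\\ \hline\hline
$8$, $16$ & arbitrary & yes & \cite{DM}\\ \hline
$24$ & $V_1\neq0$ & yes & \cite{MS}\\ \hline
$24$ & $V^\natural$ & yes & \cite{FLM}\\ \hline\hline
$576$ & $V[24]$ & no & Corollary \ref{CMain}\\ \hline
$24(p+1)$, $p$ large & $V[p+1]$ & no & Corollary \ref{CMain}\\ \hline
\end{tabular}
\end{table}

Our method resembles in outline Shimakura's solution of the isomorphism problem for $V_L^+$ in \cite{Sh}.
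There, the module $V_N^-$ is carried across an isomorphism $V_N^+\cong V_L^+$, its possible images are listed, and each case is decided by comparing lowest weights and the dimensions of weight $1$ subspaces.
For a general group $G$ there is no simple current like $V_N^-$, and we are given only an embedding $X^G\to V[m]$.
We carry across a vector which records the weight $1$ subspace, namely the Casimir vector of $X_1$ of weight $4$.
It lies in $X^G$ for every $G$.
The proof has three steps.

(i): The primary vectors of weight $4$ in $V[m]$ form a commutative algebra.
The Casimir vector yields an idempotent $e$ of this algebra, and the norm of $e$ is a rational number determined by $\dim X_1$ (Theorem \ref{TNec}).
Neither $G$ nor the Lie algebra structure of $X_1$ enters the formula.

(ii): We list the possible images.
The algebra has dimension $2$, and we compute it by Norton's trace formula.
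It has three non-zero idempotents, two of which have irrational norms (Proposition \ref{PIdem}).

(iii): Hence $e$ is the remaining idempotent.
Comparing the norms, we obtain $\dim X_1=3528m(m-1)/(141m-41)$, which is not an integer.

\medskip

Some of the ingredients have appeared elsewhere.
Casimir vectors were used to study VOAs with large symmetry in \cite{Ma,Tu09,MMS}.
The self-coupling of a primary vector of weight $4$ is a standard invariant of $W$-algebras (cf.\ \cite{CGKV}).
Orbifolds of tensor powers of $V^\natural$ were considered in \cite{Lin}, and the existence of $V[m]$ is an application of \cite{DNR,EG,JF} and of the recent result \cite{Ri} on non-solvable orbifolds.
Our contribution is the obstruction (i) and its evaluation (ii), (iii).

\section{Preliminaries}

This section fixes notation and states the known results on which we rely.

\subsection{Vertex operator algebras}
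We follow \cite{FLM,FHL} for VOAs and their modules, and we work over $\C$.

Let $V=\bigoplus_nV_n$ be a VOA with vacuum $\vac$, conformal vector $\omega$ and central charge $c$.
We write $Y(v,z)=\sum_{n}v_{(n)}z^{-n-1}$ and $L_n=\omega_{(n+1)}$.
The VOA $V$ is \emph{of CFT type} if $V_n=0$ for $n<0$ and $V_0=\C\vac$.
It is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT type.
A strongly rational VOA is \emph{holomorphic} if it is its own only irreducible module.
A \emph{conformal embedding} is an injective homomorphism of vertex algebras which preserves the conformal vectors.
A homogeneous vector $v$ is \emph{quasi-primary} if $L_1v=0$, and \emph{primary} if $L_1v=L_2v=0$.

Assume that $V$ is simple, self-dual and of CFT type.
Then $L_1V_1=0$, and $V$ has a unique non-degenerate symmetric invariant bilinear form with $(\vac,\vac)=1$ (\cite{FHL,Li}).
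The adjoint of $L_n$ is $L_{-n}$.
If $v\in V_k$ is quasi-primary, then the adjoint of $v_{(n)}$ is $(-1)^kv_{(2k-2-n)}$.
In particular, for $k=4$ the operator $v_{(3)}$ is self-adjoint and $v_{(7)}v=(v,v)\vac$.
The action of $L_{-1},L_0,L_1$ gives
\begin{equation}\label{Eq:qp}
V_4=\{v\in V_4\mid L_1v=0\}\oplus L_{-1}V_3,
\end{equation}
and the skew-symmetry gives
\begin{equation}\label{Eq:skew}
u_{(3)}v-v_{(3)}u\in L_{-1}V_3\qquad(u,v\in V_4).
\end{equation}

For $c>0$, set
\begin{equation}\label{Eq:lambda}
t=\frac{5}{5c+22},\qquad \lambda=t\Big(L_{-2}^2\vac-\frac35L_{-4}\vac\Big).
\end{equation}
The weight $4$ subspace of the subVOA generated by $\omega$ is spanned by $\lambda$ and $L_{-1}^2\omega$.
By the Virasoro relations,
\begin{equation}\label{Eq:zero}
L_1\lambda=0,\qquad L_2\lambda=\omega,\qquad
\lambda_{(3)}=t\Big(L_0^2+\frac15L_0+2\sum_{k\ge1}L_{-k}L_k\Big).
\end{equation}
Hence $\lambda_{(3)}$ acts as $\frac{22}{5}t$ on primary vectors of weight $2$, and as $\frac{84}{5}t$ on those of weight $4$.

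\subsection{Orbifold constructions}
Throughout this subsection, $T$ is a strongly rational holomorphic VOA of central charge $c$ and $\Gamma$ is a finite subgroup of $\Aut(T)$.

For $\gamma\in\Gamma$, set $Z_\gamma(\tau)=\Tr_T\gamma e^{2\pi i\tau(L_0-c/24)}$.
By \cite{DLM}, there is a unique irreducible $\gamma$-twisted $T$-module, and its character is a non-zero multiple of $Z_\gamma(-1/\tau)$.
(Some conventions replace $\gamma$ by $\gamma^{-1}$ here, which makes no difference below.)
We denote its lowest weight by $\rho(\gamma)$.

The VOA $T^\Gamma$ is $C_2$-cofinite by \cite[Corollary 7.1]{Ri} (cf.\ \cite{Mi2}), and hence strongly rational by \cite[Corollary 4.23]{Mc}.
For solvable $\Gamma$ this is due to \cite{Mi,CM}.
Thus the regularity hypotheses in the following results are satisfied.

\begin{pro}[\cite{DNR,DRX}, cf.\ \cite{EG}]\label{PAn}
Assume that $\rho(\gamma)>0$ for all $\gamma\neq1$.
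\begin{enumerate}
\item Every irreducible $T^\Gamma$-module occurs in the irreducible $\gamma$-twisted $T$-module for some $\gamma\in\Gamma$.
\item There is a class $\an(T,\Gamma)\in H^3(\Gamma,\C^\times)$, called the \emph{anomaly}, such that the category of $T^\Gamma$-modules is equivalent, as a modular tensor category, to the Drinfeld center of $\mathrm{Vec}_\Gamma^{\an(T,\Gamma)}$.
The irreducible submodules of $T$ correspond to the simple objects of degree $1\in\Gamma$.
\item The anomaly is compatible with restriction to subgroups, and it is additive for diagonal actions on tensor products.
\end{enumerate}
\end{pro}

The next lemma is the orbifold construction in the form that we need.

\begin{lem}[cf.\ \cite{EG}]\label{LOrb}
Assume that $\rho(\gamma)>4$ for all $\gamma\neq1$ and that $\an(T,\Gamma)=0$.
Then there is a strongly rational holomorphic VOA $V\supset T^\Gamma$, with the same conformal vector, such that $V_n=(T^\Gamma)_n$ for $n\le4$.
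\end{lem}

\begin{proof}
The group algebra $\C[\Gamma]$, with its natural grading and the conjugation action, is a Lagrangian algebra with trivial twist in the center of $\mathrm{Vec}_\Gamma$.
By \cite{HKL}, it defines a strongly rational extension $V$ of $T^\Gamma$ whose modules are the local $\C[\Gamma]$-modules.
Hence $V$ is holomorphic.
The part of $\C[\Gamma]$ of degree $1$ is the unit object.
By Proposition \ref{PAn}, each of the other constituents of $V$ occurs in a $\gamma$-twisted module with $\gamma\neq1$, and so has lowest weight greater than $4$.
\end{proof}

\begin{lem}[\cite{EG}]\label{LPerm}
If $c\in24\Z$, then every subgroup of the symmetric group $S_m$ acts on $T^{\otimes m}$ with trivial anomaly.
\end{lem}

\subsection{The moonshine VOA}
The VOA $V^\natural$ is strongly rational and holomorphic of central charge $24$, with $V^\natural_1=0$ and $\Aut(V^\natural)=\M$.
The group $\M$ is perfect and has trivial Schur multiplier.
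Set
$$d=196883=47\cdot59\cdot71.$$

\begin{lem}\label{LMoon}
\begin{enumerate}
\item {\rm(\cite{FLM})} The primary vectors in $V_2^\natural$ form an irreducible $\M$-module of dimension $d$, which is the orthogonal complement of $\omega$.
\item {\rm(\cite{CN,Bo}, cf.\ \cite{Ma})} For $n\le11$, every $\M$-invariant vector in $V^\natural_n$ lies in the subVOA generated by $\omega$.
\item {\rm(Norton's formula, \cite{Ma})} For $u,v\in V_2^\natural$,
$$\Tr_{V_2^\natural}u_{(1)}v_{(1)}=4620(u,v)+5084(u,\omega)(v,\omega).$$
\item {\rm(\cite{CN,Bo}, cf.\ \cite{Tu95})} For $1\neq g\in\M$, either $\rho(g)\ge1$, or $\rho(g)=1-1/N$ for some integer $N\ge2$.
In particular, $\rho(g)\ge1/2$.
\item {\rm(\cite{JF})} The anomaly $\an(V^\natural,\M)$ has order $24$.
\end{enumerate}
\end{lem}

\begin{rem}
In \cite{JF}, (5) is formulated by means of conformal nets; see \cite{OA} for the equivalence between the representation categories of a unitary strongly rational VOA and of its net.
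We use (5) only to know that $m\cdot\an(V^\natural,\M)=0$.
This is automatic if $|\M|$ divides $m$, so the existence of infinitely many counterexamples does not depend on (5).
\end{rem}

\section{An obstruction to embeddings of fixed-point subVOAs}

\subsection{The algebra $P(V)$}
Let $V$ be a simple self-dual VOA of CFT type with $c>0$ and $V_2=\C\omega$.
In this subsection, we attach a commutative algebra to $V$.

Let $P(V)$ be the space of primary vectors in $V_4$.
If $v\in V_4$ is quasi-primary, then $L_2v=k\omega$ for some $k\in\C$, and $v-k\lambda$ is primary.
Hence (\ref{Eq:qp}) refines to an orthogonal decomposition
\begin{equation}\label{Eq:dec}
V_4=P(V)\oplus\C\lambda\oplus L_{-1}V_3.
\end{equation}
For $u,v\in P(V)$, let $u*v$ be the component of $u_{(3)}v$ in $P(V)$.
This product is commutative by (\ref{Eq:skew}).
Since $u_{(3)}$ is self-adjoint, $(u*v,w)$ is symmetric in $u,v,w\in P(V)$.
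The \emph{norm} of $v$ is $(v,v)$.

\begin{dfn}
A vector $b$ of weight $4$ in a VOA of central charge $c>0$ is \emph{closed with parameter $x$} if
$$L_1b=0,\qquad L_2b=\omega,\qquad b_{(3)}b\in\C b+\C L_{-1}^2\omega,\qquad b_{(7)}b=\frac{cx}{2}\vac.$$
\end{dfn}

These conditions are preserved by conformal embeddings.
Set
\begin{equation}\label{Eq:nu}
\nu(x)=2+\frac{84}{5}(x-2t).
\end{equation}

\begin{lem}\label{LClosed}
Let $b\in V_4$ be closed with parameter $x$, and set $w=b-\lambda$.
Then $w\in P(V)$, $(w,w)=\frac c2(x-t)$ and $w*w=\nu(x)w$.
\end{lem}

\begin{proof}
By (\ref{Eq:zero}), $w$ is primary.
Since $L_3=[L_2,L_1]$ and $2L_4=[L_3,L_1]$, we have $L_3b=L_4b=0$.
Hence $(\lambda,b)=t(\vac,L_2^2b)=ct/2$.
In the same way $(\lambda,\lambda)=ct/2$, and the formula for $(w,w)$ follows.

Write $b_{(3)}b\in\mu b+\C L_{-1}^2\omega$.
By the self-adjointness of $b_{(3)}$, (\ref{Eq:skew}) and (\ref{Eq:zero}),
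$$\mu\frac{ct}{2}=(\lambda,b_{(3)}b)=(\lambda_{(3)}b,b)=t\Big(\frac{84}{5}(b,b)+2(\omega,\omega)\Big)=\frac{ct}{2}\Big(\frac{84}{5}x+2\Big).$$
Thus $\mu=2+\frac{84}{5}x$.
Now
$$w_{(3)}w=b_{(3)}b-\lambda_{(3)}w-w_{(3)}\lambda-\lambda_{(3)}\lambda.$$
The components in $P(V)$ of the four products on the right are $\mu w$, $\frac{84}{5}tw$, $\frac{84}{5}tw$ and $0$, respectively.
Therefore $w*w=\nu(x)w$.
\end{proof}

\subsection{The Casimir vector of the weight $1$ subspace}
In this subsection, we show that $X^G$ contains a closed vector whose parameter determines $\dim X_1$.

\begin{pro}\label{PCas}
Let $X$ be a simple self-dual VOA of CFT type with $c>0$ and $n=\dim X_1>0$.
Let $G$ be a subgroup of $\Aut(X)$ such that $(X^G)_2=\C\omega$.
Then $X^G$ contains a closed vector with parameter
\begin{equation}\label{Eq:x}
x=\frac{5}{72}\Big(1+\frac{5c}{n}\Big).
\end{equation}
\end{pro}

\begin{proof}
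For $u\in X_1$, we abbreviate $u_{(j)}$ to $u_j$.
The space $X_1$ is a Lie algebra under $[u,v]=u_0v$, and $u_1v=\langle u,v\rangle\vac$ defines a non-degenerate symmetric invariant form on it.
The adjoint of $u_j$ is $-u_{-j}$, and
\begin{equation}\label{Eq:aff}
[u_i,v_j]=[u,v]_{i+j}+i\langle u,v\rangle\delta_{i+j,0},\qquad [L_i,u_j]=-ju_{i+j}.
\end{equation}
Let $u^1,\dots,u^n$ be an orthonormal basis for $\langle\cdot,\cdot\rangle$, and set
$$\kappa_{ij}=\sum_au^a_{-i}u^a_{-j}\vac\quad(i,j\ge1),\qquad \Omega=\sum_a(\operatorname{ad}u^a)^2\in\operatorname{End}(X_1).$$
The vector $\kappa_{ij}=\kappa_{ji}$ does not depend on the basis, and hence it lies in $X^G$.

By the assumption, $\kappa_{11}\in\C\omega$.
Since $L_2\kappa_{11}=n\vac$ and $L_2\omega=\frac c2\vac$, we have
\begin{equation}\label{Eq:k11}
\kappa_{11}=\frac{2n}{c}\omega.
\end{equation}
For $u\in X_1$, (\ref{Eq:aff}) gives $u_1\kappa_{11}=(\Omega+2)u$ and $u_1\omega=u$.
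Thus $\Omega$ is the scalar $2n/c-2$.

Set $b_0=\kappa_{31}-\frac34\kappa_{22}$.
By (\ref{Eq:aff}),
$$L_1\kappa_{31}=3\kappa_{21},\qquad L_1\kappa_{22}=4\kappa_{21},\qquad L_2\kappa_{31}=3\kappa_{11},\qquad L_2\kappa_{22}=0.$$
Hence $b=\frac{c}{6n}b_0$ satisfies $L_1b=0$ and $L_2b=\omega$.
Moreover, $L_{-1}^2\kappa_{11}=4\kappa_{31}+2\kappa_{22}$, so that
\begin{equation}\label{Eq:K}
b_0=\frac52\kappa_{31}-\frac38L_{-1}^2\kappa_{11},\qquad
K:=\C\kappa_{31}+\C\kappa_{22}=\C b+\C L_{-1}^2\omega.
\end{equation}

Next, we show that $b_{(3)}$ preserves $K$.
For $u\in X_1$, the tensor $\sum_a[u,u^a]\otimes u^a$ is antisymmetric, and $\sum_a[[u,u^a],u^a]=\Omega u$.
Together with (\ref{Eq:aff}), this gives $u_0K=u_4K=0$ and
\begin{equation}\label{Eq:lower}
\begin{aligned}
u_2\kappa_{31}&=\tfrac12\Omega\,u_{-2}\vac,&\qquad u_2\kappa_{22}&=(\Omega+4)u_{-2}\vac,\\
u_3\kappa_{31}&=(\Omega+3)u,& u_3\kappa_{22}&=\Omega u.
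\end{aligned}
\end{equation}
Set $S_j=\sum_au^a_{-j}u^a_j$ for $j\ge0$.
Then $S_2K\subset\C\kappa_{22}$, $S_3K\subset\C\kappa_{31}$, and $S_jK=0$ for $j=0$ and for $j\ge4$.
By (\ref{Eq:k11}), we have $S_0+2\sum_{j\ge1}S_j=\frac{2n}{c}L_0$, and hence $S_1$ also preserves $K$.
The field $Y(b,z)$ is a linear combination of the sums over $a$ of normally ordered products of two derivatives of $Y(u^a,z)$.
Therefore $b_{(3)}$ acts on $X_4$ as a linear combination of the $S_j$, and $b_{(3)}b\in K$.

Finally, (\ref{Eq:lower}) shows that $u_3b_0=(3+\frac14\Omega)u=\frac{5c+n}{2c}u$.
Since $b_0$ is orthogonal to $L_{-1}X_3$, (\ref{Eq:K}) gives
$$(b_0,b_0)=\frac52(\kappa_{31},b_0)=\frac52\sum_a(\vac,u^a_1u^a_3b_0)=\frac{5n(5c+n)}{4c}.$$
Thus $(b,b)=\frac{5c(5c+n)}{144n}=\frac{cx}{2}$.
\end{proof}

\begin{rem}
If $b=\lambda$, then $x=t$, that is, $n=c(5c+22)/(10-c)$.
This recovers the dimension formula of \cite{MMS,Tu09}.
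For example, $c=8$ gives $n=248$.
\end{rem}

Combining the results above, we obtain the obstruction.

\begin{thm}\label{TNec}
Let $V$ and $X$ be simple self-dual VOAs of CFT type with central charge $c\ge24$ such that $V_2=\C\omega$ and $n=\dim X_1>0$.
Assume that there is a conformal embedding $X^G\to V$ for some subgroup $G$ of $\Aut(X)$.
Then $P(V)$ has a non-zero idempotent of norm
$$\frac{c(x-t)}{2\nu(x)^2},\qquad\text{where}\quad x=\frac{5}{72}\Big(1+\frac{5c}{n}\Big).$$
\end{thm}

\begin{proof}
The embedding shows that $(X^G)_2=\C\omega$.
By Proposition \ref{PCas}, $X^G$ contains a closed vector with parameter $x$.
Let $b$ be its image in $V$.
Since $x>5/72>5/142\ge t$, we have $x-t>0$ and $\nu(x)>2-\frac{84}{5}t>0$.
By Lemma \ref{LClosed}, $(b-\lambda)/\nu(x)$ is the required idempotent.
\end{proof}

\section{The embedding problem for the VOAs $V[m]$}

Throughout this section, $p$ is a prime with $p\equiv-1\pmod{24}$, and
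$$m=p+1,\qquad c=24m,\qquad t=\frac{5}{2(60m+11)}.$$

\subsection{VOAs $V[m]$}
In this subsection, we construct the examples.

Set $T=(V^\natural)^{\otimes m}$.
The group $H=PSL_2(p)$ acts $2$-transitively on the $m$ points of the projective line over $\mathbb{F}_p$, and a non-identity element fixes at most two points.
Let $\Gamma=\M\times H$ act on $T$, where $\M$ acts diagonally and $H$ permutes the tensor factors.

\begin{lem}\label{LWt}
We have $\rho(\gamma)\ge12$ for all $1\neq\gamma\in\Gamma$, and $\an(T,\Gamma)=0$.
\end{lem}

\begin{proof}
Let $\gamma=(g,\pi)$ and let $\ell_1,\dots,\ell_k$ be the lengths of the cycles of $\pi$.
Then $Z_\gamma(\tau)=\prod_iZ_{g^{\ell_i}}(\ell_i\tau)$, where the factors are trace functions on $V^\natural$.
Replacing $\tau$ by $-1/\tau$ and comparing the leading exponents, we obtain $\rho(\gamma)-m=\sum_i(\rho(g^{\ell_i})-1)/\ell_i$.
Hence
$$\rho(\gamma)=\sum_{i=1}^k\Big(\ell_i-\frac1{\ell_i}+\frac{\rho(g^{\ell_i})}{\ell_i}\Big).$$
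By Lemma \ref{LMoon} (4), all summands are non-negative.
If $\pi=1$, then $g\neq1$ and $\rho(\gamma)=m\rho(g)\ge m/2\ge12$.
If $\pi\neq1$, then $\rho(\gamma)\ge\frac34(m-2)>12$, because $\ell-1/\ell\ge\frac34\ell$ for $\ell\ge2$.

Since $H_1(\M,\Z)=H_2(\M,\Z)=0$, the K\"unneth formula gives $H_3(\Gamma,\Z)=H_3(\M,\Z)\oplus H_3(H,\Z)$.
Thus a class in $H^3(\Gamma,\C^\times)=\operatorname{Hom}(H_3(\Gamma,\Z),\C^\times)$ vanishes if its restrictions to $\M$ and $H$ do.
By Proposition \ref{PAn} (3) and Lemma \ref{LMoon} (5), the restriction of $\an(T,\Gamma)$ to $\M$ is $m\cdot\an(V^\natural,\M)=0$.
Its restriction to $H$ is zero by Lemma \ref{LPerm}.
\end{proof}

Hence Lemma \ref{LOrb} provides a strongly rational holomorphic VOA of central charge $24m$, which we denote by $V[m]$, such that
\begin{equation}\label{Eq:low}
T^\Gamma\subset V[m],\qquad V[m]_n=(T^\Gamma)_n\quad(n\le4).
\end{equation}
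Only (\ref{Eq:low}) will be used, so the choices made in the construction play no role.

\subsection{Algebras $P(V[m])$}
In this subsection, we determine the algebra $P(V[m])$ and its idempotents.
By (\ref{Eq:low}), all computations can be done in $T$.

For $v\in V^\natural$, let $v^{[i]}\in T$ be the vector with $v$ in the $i$-th factor and $\vac$ in the others.
Let $\omega_i$ and $\lambda_i$ be the conformal vector and the vector (\ref{Eq:lambda}) of the $i$-th factor.
The value of the constant in (\ref{Eq:lambda}) for central charge $24$ is
$$x_0=\frac5{142},\qquad\text{and}\qquad x_0-t=\frac{150(m-1)}{71(60m+11)}.$$
Let $v_1,\dots,v_d$ be an orthonormal basis of the space of primary vectors in $V_2^\natural$.
Set
$$A=\sum_{i=1}^m\lambda_i-\lambda,\qquad B_{\{i,j\}}=\sum_{a=1}^d(v_a^{[i]})_{(-1)}v_a^{[j]}\quad(i\neq j),\qquad B=\sum_{i<j}B_{\{i,j\}}.$$

\begin{lem}\label{LAlg}
We have $V[m]_2=\C\omega$, and $\{A,B\}$ is an orthogonal basis of $P(V[m])$ with
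$$(A,A)=12m(x_0-t),\qquad(B,B)=d\binom m2.$$
The product is given by $A*A=\nu_0A$, $A*B=\eta B$ and $B*B=\alpha A+\beta B$, where
\begin{align*}
\nu_0&=\nu(x_0),&\eta&=\frac{44}{5}x_0-\frac{84}{5}t=\frac{20(66m-137)}{71(60m+11)},\\
\alpha&=\frac{d(66m-137)}{180},&\beta&=\frac23(3m+6923).
\end{align*}
\end{lem}

\begin{proof}
Since $V_1^\natural=0$, the space $T_n$ is the sum of $m$ copies of $V_n^\natural$ for $n=2,3$.
By Lemma \ref{LMoon} (2) and the transitivity of $H$, we have $V[m]_2=\C\omega$ and $V[m]_3=\C L_{-1}\omega$.
The space $T_4$ is the sum of $m$ copies of $V_4^\natural$ and $\binom m2$ copies of $V_2^\natural\otimes V_2^\natural$.
By Lemma \ref{LMoon} (1), (2) and the $2$-transitivity of $H$, the space $V[m]_4$ has the basis
$$L_{-1}^2\omega,\qquad\sum_i\lambda_i,\qquad\sum_{i<j}(\omega_i)_{(-1)}\omega_j,\qquad B.$$
Hence $\dim P(V[m])=2$ by (\ref{Eq:dec}).
The vector $B$ is primary, has norm $d\binom m2$, and is orthogonal to the subVOA generated by the $\omega_i$, which contains $A$.

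We have $(\lambda_i)_{(3)}\lambda_j=0$ for $i\neq j$, and $(\lambda_i)_{(3)}\lambda_i$ is a combination of $\lambda_i$ and $L_{-1}^2\omega_i$ with coefficients independent of $i$.
Moreover, $(\lambda_i,\lambda_j)=12x_0\delta_{ij}$.
Thus $\sum_i\lambda_i$ is closed with parameter $x_0$, and the assertions on $(A,A)$ and $A*A$ follow from Lemma \ref{LClosed}.

By (\ref{Eq:zero}), $(\lambda_k)_{(3)}$ acts on $B_{\{i,j\}}$ as $\frac{22}{5}x_0$ if $k\in\{i,j\}$, and as $0$ otherwise.
Since $\lambda_{(3)}B=\frac{84}{5}tB$, we obtain $A*B=\eta B$.
It follows from $(B*B,A)=(A*B,B)$ that $\alpha=\eta(B,B)/(A,A)$, which is the stated value.

It remains to compute $\beta=(B,B_{(3)}B)/(B,B)$.
For $2$-element sets $I,J,K$, the number $(B_I,(B_J)_{(3)}B_K)$ is zero if some index lies in exactly one of the three sets.
Hence only two configurations contribute.
If $I,J,K$ are the three sides of a triangle, then the number is $d$, because $(v_a)_{(3)}v_b=\delta_{ab}\vac$.
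There are $m(m-1)(m-2)$ such ordered triples.
If $I=J=K$, then the number is $\sum_{a,b,e}(v_e,(v_a)_{(1)}v_b)^2$.
Let us compute the trace in Lemma \ref{LMoon} (3) for $u=v=v_a$ in the orthonormal basis $v_1,\dots,v_d,\omega/\sqrt{12}$ of $V_2^\natural$.
Since $(v_a)_{(1)}$ is self-adjoint and maps $\omega$ to $2v_a$, we obtain
$$4620=\sum_{b,e}(v_e,(v_a)_{(1)}v_b)^2+\frac23.$$
Therefore
$$(B,B_{(3)}B)=d\binom m2\Big(2(m-2)+\frac{13858}{3}\Big),$$
which gives the value of $\beta$.
\end{proof}

Set
$$\Delta(m)=m^2-137732m+5620804.$$
Since $\nu_0-2\eta=2-\frac45x_0=\frac{140}{71}$, Lemma \ref{LAlg} gives
\begin{equation}\label{Eq:disc}
\beta^2-4\alpha(\nu_0-2\eta)=\frac49\big((3m+6923)^2-19411(66m-137)\big)=4\Delta(m).
\end{equation}

\begin{lem}\label{LDelta}
The integer $\Delta(m)$ is a square for only finitely many $m$, and $\Delta(24)$ is not a square.
\end{lem}

\begin{proof}
We have $\Delta(m)=(m-68866)^2-4736905152$, and a non-zero integer is a difference of two squares in only finitely many ways.
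Moreover, $\Delta(24)=2315812$ lies strictly between $1521^2$ and $1522^2$.
\end{proof}

\begin{pro}\label{PIdem}
Assume that $\Delta(m)$ is not a square.
Then $A/\nu_0$ is the only non-zero idempotent of $P(V[m])$ whose norm is a rational number.
\end{pro}

\begin{proof}
Note that $\nu_0,\eta,\alpha,\beta$ and $(A,A)$ are positive rational numbers.
Let $e=rA+sB$, $r,s\in\C$, be a non-zero idempotent of rational norm.
If $s=0$, then $e=A/\nu_0$.
Assume that $s\neq0$.
By Lemma \ref{LAlg},
\begin{equation}\label{Eq:idem}
\nu_0r^2+\alpha s^2=r,\qquad 2\eta r+\beta s=1.
\end{equation}
Eliminating $s$, we see that $r$ is a root of
$$f(y)=(\nu_0\beta^2+4\alpha\eta^2)y^2-(\beta^2+4\alpha\eta)y+\alpha.$$
By (\ref{Eq:disc}), the discriminant of $f$ is $4\beta^2\Delta(m)$.
Hence $f$ is irreducible over $\Q$.

On the other hand, $\eta(B,B)=\alpha(A,A)$ and (\ref{Eq:idem}) give
$$\frac{\eta\,(e,e)}{(A,A)}=\eta r^2+\alpha s^2=r-(\nu_0-\eta)r^2.$$
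Thus $r$ is also a root of $(\nu_0-\eta)y^2-y+k$ for some $k\in\Q$.
This polynomial must be a scalar multiple of $f$, and so
$$(\nu_0-\eta)(\beta^2+4\alpha\eta)=\nu_0\beta^2+4\alpha\eta^2.$$
By (\ref{Eq:disc}), this equation says that $4\eta\Delta(m)=0$, which is impossible.
\end{proof}

\subsection{VOAs $V[m]$ and $V_L^G$}
We are ready to prove the main result.

\begin{thm}\label{TMain}
Assume that $\Delta(m)$ is not a square.
Let $X$ be a simple self-dual VOA of CFT type and let $G$ be any subgroup of $\Aut(X)$.
If there is a conformal embedding of $X^G$ into $V[m]$, then $X_1=0$.
\end{thm}

\begin{proof}
Suppose that $n=\dim X_1>0$, and let $x$ be as in (\ref{Eq:x}).
By Lemma \ref{LAlg} and Theorem \ref{TNec}, $P(V[m])$ has a non-zero idempotent of norm $c(x-t)/(2\nu(x)^2)$, which is rational.
By Proposition \ref{PIdem}, this idempotent is $A/\nu_0$.
Hence
\begin{equation}\label{Eq:norms}
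\frac{x-t}{\nu(x)^2}=\frac{x_0-t}{\nu(x_0)^2}.
\end{equation}
Set $\xi=x-t$, $\xi_0=x_0-t$ and $\sigma=\frac5{42}-t$.
Then $\nu(x)=\frac{84}{5}(\xi+\sigma)$ and $\nu(x_0)=\frac{84}{5}(\xi_0+\sigma)$, so (\ref{Eq:norms}) is equivalent to
$$(\xi-\xi_0)(\xi\xi_0-\sigma^2)=0.$$

(i) Assume that $\xi=\xi_0$.
Then $x=5/142$, whereas $x>5/72$ by (\ref{Eq:x}).

(ii) Assume that $\xi\xi_0=\sigma^2$.
We have
$$\xi=\frac{25m}{3n}+\frac{25(12m-5)}{72(60m+11)},\qquad \xi_0=\frac{150(m-1)}{71(60m+11)},\qquad\sigma=\frac{25(6m-1)}{21(60m+11)}.$$
Hence
$$\frac{m}{3n}=\frac{284(6m-1)^2-147(12m-5)(m-1)}{10584(m-1)(60m+11)}.$$
The numerator on the right is $(60m+11)(141m-41)$, and we obtain
$$n=\frac{3528\,m(m-1)}{141m-41}.$$
Set $N=141m-41$.
Since $n$ is an integer and $141^2m(m-1)\equiv-4100\pmod N$, the number $N$ divides $3528\cdot4100=2^5\cdot3^2\cdot5^2\cdot7^2\cdot41$.
As $m\in24\Z$, the number $N$ is prime to $6$ and at least $3343$.
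Thus $N$ is $7175$, $10045$ or $50225$.
Then $N+41$ is congruent to $25$, $75$ or $70$ modulo $141$, respectively, which contradicts $N+41=141m$.

Both cases are impossible, and therefore $X_1=0$.
\end{proof}

\begin{cor}\label{CMain}
For $p=23$, and for all but finitely many primes $p\equiv-1\pmod{24}$, there is a strongly rational holomorphic VOA of central charge $24(p+1)$ which admits no conformal embedding of $V_L^G$, for any positive-definite even lattice $L$ and any subgroup $G$ of $\Aut(V_L)$.
In particular, infinitely many strongly rational holomorphic VOAs are not orbifolds of lattice VOAs, and one of them has central charge $576$.
\end{cor}

\begin{proof}
If $V_L^G$ embeds conformally into $V[p+1]$, then $L$ has rank $24(p+1)$, and so $(V_L)_1\neq0$.
The VOA $V_L$ is simple, self-dual and of CFT type.
Hence the first assertion follows from Theorem \ref{TMain} and Lemma \ref{LDelta}.
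By Dirichlet's theorem, there are infinitely many primes $p\equiv-1\pmod{24}$.
\end{proof}

\begin{rem}
The VOA $(V^\natural)^{\otimes m}$ contains $(V_\Lambda^+)^{\otimes m}$, and hence it is an orbifold of $V_{\Lambda^{\oplus m}}$.
Since $V[m]$ is an orbifold of $(V^\natural)^{\otimes m}$, Corollary \ref{CMain} also shows that two successive orbifold constructions cannot in general be replaced by a single one, even if the initial lattice is changed.
We do not claim that $576$ is the smallest central charge of a counterexample.
\end{rem}

\begin{thebibliography}{CGKV}

\bibitem[Bo]{Bo} R.E. Borcherds, Monstrous moonshine and monstrous Lie superalgebras, \emph{Invent. Math.} \textbf{109} (1992), 405--444.

\bibitem[CGKV]{CGKV} C. Candu, M.R. Gaberdiel, M. Kelm and C. Vollenweider, Even spin minimal model holography, \emph{J. High Energy Phys.} (2013), no. 1, 185.

\bibitem[CM]{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.

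\bibitem[CN]{CN} J.H. Conway and S.P. Norton, Monstrous moonshine, \emph{Bull. London Math. Soc.} \textbf{11} (1979), 308--339.

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, \emph{Comm. Math. Phys.} \textbf{214} (2000), 1--56.

\bibitem[DM]{DM} C. Dong and G. Mason, Holomorphic vertex operator algebras of small central charge, \emph{Pacific J. Math.} \textbf{213} (2004), 253--266.

\bibitem[DNR]{DNR} C. Dong, S.-H. Ng and L. Ren, Orbifolds and minimal modular extensions, arXiv:2108.05225.

\bibitem[DRX]{DRX} C. Dong, L. Ren and F. Xu, On orbifold theory, \emph{Adv. Math.} \textbf{321} (2017), 1--30.

\bibitem[EMS]{EMS} J. van Ekeren, S. M\"oller and N.R. Scheithauer, Construction and classification of holomorphic vertex operator algebras, \emph{J. Reine Angew. Math.} \textbf{759} (2020), 61--99.

\bibitem[EG]{EG} D.E. Evans and T. Gannon, Reconstruction and local extensions for twisted group doubles, and permutation orbifolds, \emph{Trans. Amer. Math. Soc.} \textbf{375} (2022), 2789--2826.

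\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, \emph{Mem. Amer. Math. Soc.} \textbf{104} (1993).

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, \emph{Vertex operator algebras and the Monster}, Pure and Appl. Math. 134, Academic Press, 1988.

\bibitem[GK]{GK} T. Gem\"unden and C.A. Keller, Non-abelian orbifolds of lattice vertex operator algebras, \emph{J. Algebra} \textbf{585} (2021), 656--696.

\bibitem[HKL]{HKL} Y.-Z. Huang, A. Kirillov Jr. and J. Lepowsky, Braided tensor categories and extensions of vertex operator algebras, \emph{Comm. Math. Phys.} \textbf{337} (2015), 1143--1159.

\bibitem[JF]{JF} T. Johnson-Freyd, The Moonshine anomaly, \emph{Comm. Math. Phys.} \textbf{365} (2019), 943--970.

\bibitem[LS]{LS} C.H. Lam and H. Shimakura, Extra automorphisms of cyclic orbifolds of lattice vertex operator algebras, arXiv:2103.08085.

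\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} \textbf{96} (1994), 279--297.

\bibitem[Lin]{Lin} Y.-H. Lin, Topological modularity of Monstrous Moonshine, arXiv:2207.14076.

\bibitem[MMS]{MMS} H. Maruoka, A. Matsuo and H. Shimakura, Classification of vertex operator algebras of class $\mathcal{S}^4$ with minimal conformal weight one, \emph{J. Math. Soc. Japan} \textbf{68} (2016), 1369--1388.

\bibitem[Ma]{Ma} A. Matsuo, Norton's trace formulae for the Griess algebra of a vertex operator algebra with larger symmetry, \emph{Comm. Math. Phys.} \textbf{224} (2001), 565--591.

\bibitem[Mc]{Mc} R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, \emph{Comm. Math. Phys.} \textbf{383} (2021), 1939--2019.

\bibitem[Mi1]{Mi} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, \emph{Comm. Math. Phys.} \textbf{335} (2015), 1279--1286.

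\bibitem[Mi2]{Mi2} M. Miyamoto, $C_2$-cofiniteness of orbifold models for finite groups, arXiv:1812.00570.

\bibitem[MS]{MS} S. M\"oller and N.R. Scheithauer, Dimension formulae and generalised deep holes of the Leech lattice vertex operator algebra, \emph{Ann. of Math.} \textbf{197} (2023), 221--288.

\bibitem[OA]{OA} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, 2026, github.com/openai/math.

\bibitem[Ri]{Ri} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem[Sh]{Sh} H. Shimakura, On isomorphism problems for vertex operator algebras associated with even lattices, \emph{Proc. Amer. Math. Soc.} \textbf{140} (2012), 3333--3348.

\bibitem[Tu1]{Tu95} M.P. Tuite, On the relationship between Monstrous Moonshine and the uniqueness of the Moonshine module, \emph{Comm. Math. Phys.} \textbf{166} (1995), 495--532.

\bibitem[Tu2]{Tu09} M.P. Tuite, Exceptional vertex operator algebras and the Virasoro algebra, \emph{Contemp. Math.} \textbf{497} (2009), 213--225.

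\end{thebibliography}

\end{document}
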